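# Ziegler spectra need not be sober, and undefined width need not give superdecomposable modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give negative answers, in ZFC, to two problems in the model theory of modules. First, over every uncountable field the Ziegler spectrum of the 3-Kronecker algebra is not sober, and elementary duality is not induced by a map on points. Second, over suitable fields this algebra has a definable subcategory of undefined width with no superdecomposable pure-injective module. So countability cannot be removed from Herzog's theorem of 1993 or from Ziegler's theorem of 1984.

## 1. Introduction

The Ziegler spectrum of a ring is the space of its indecomposable pure-injective modules. Its closed sets correspond to definable subcategories [Zi, Pr2].

**The sobriety problem.** Call a space *sober* if every irreducible closed subset is the closure of a point. Herzog [He1] constructed an isomorphism, called elementary duality, between the lattices of closed sets of the left and right spectra. He proved that the spectra of countable rings are sober. For those rings, duality therefore comes from a homeomorphism once topologically indistinguishable points are identified. Sobriety was later proved for Prüfer domains by Gregory [Gr1], and for serial rings and Prüfer rings by Gregory and Puninski [GP]. The existence of a non-sober Ziegler spectrum is recorded as open in [GP].

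**The width problem.** A nonzero module is *superdecomposable* if it has no indecomposable summand. Ziegler [Zi, 7.1] proved that if a definable subcategory contains a superdecomposable pure-injective, then its lattice of pp formulas has undefined width. He proved the converse when that lattice is countable. Countability has been removed for special classes of rings, such as commutative valuation rings [Pu] and von Neumann regular rings [Tr]. The general converse is recorded as open in [HP], after Theorem 2.9.

Let Λ be either the free algebra k⟨x,y⟩ or the five-dimensional path algebra over k of the quiver with two vertices and three parallel arrows.

**Theorem A.** *Let k be any uncountable field. The Ziegler spectrum of Λ has an irreducible closed subset with no generic point, whose elementary dual has a generic point. Thus the spectrum is not sober. Moreover, no homeomorphism induces elementary duality, even after indistinguishable points are identified.*

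**Theorem B.** *Let k be any field of cardinality (2^{ℵ₀})⁺. There is a definable subcategory of Mod-Λ whose lattice of pp formulas has undefined width and which contains no superdecomposable pure-injective module.*

Theorem B settles the width problem as stated for definable subcategories, or equivalently for complete theories of modules. It does not decide the special case in which the subcategory is required to be a whole module category (see [Gr2, §3]).

**Method.** Saito [Sa] identifies Serre subcategories with faces of the Grothendieck monoid, and recovers the points of a noetherian scheme as the meet-irreducible ones. We use this language for categories of pp-pairs. There, sobriety says exactly that every meet-irreducible face comes from a point. Theorem A follows from a category of quiver representations in which this fails.

For Theorem B we repeatedly adjoin objects K_m with relations [K_m] = [K_{m+1}] + [an old object]. They resemble the line bundles in Saito's monoid of a curve, and they supply uniform subobjects.

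Three ideas are borrowed from other work. The quiver in §3 is suggested by the uncountable graphs that give prime non-primitive algebras [ABR]. Section 4 is a linear version of the model-theoretic technique of generic predicates. Section 5 proves a form of Shelah's strong black box (cf. [EM, Ch. XIII]).

## 2. Preliminaries

### 2.1. Faces and points

Let 𝒜 be an essentially small abelian category. Then Ind 𝒜 is a Grothendieck category whose finitely presented objects are those of 𝒜. A subobject in Ind 𝒜 of an object of 𝒜 is a directed union of subobjects in 𝒜.

A nonzero object is *uniform* if any two nonzero subobjects have nonzero intersection. A nonzero injective is indecomposable if and only if it is uniform. It is superdecomposable if and only if it has no uniform subobject.

The Grothendieck monoid 𝖬(𝒜) has generators [C], with relations [0] = 0 and [C] = [C′] + [C/C′] for C′ ≤ C. A *face* is a submonoid F such that a+b ∈ F implies a,b ∈ F. By [Sa, §2.3], the map F ↦ {C : [C] ∈ F} is an order isomorphism from faces to Serre subcategories.

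A proper face F is *meet-irreducible* if F₁∩F₂ ⊆ F implies F₁ ⊆ F or F₂ ⊆ F. Call a Serre subcategory *realized* if it equals {C : Hom(C,E) = 0} for some indecomposable injective E of Ind 𝒜.

### 2.2. Structures

A *structure* M is a k-vector space with named subspaces of its finite powers. A *pp formula* is an existentially quantified finite conjunction of homogeneous linear equations and memberships in named subspaces. *Definable* always means pp-definable without parameters. Pp formulas commute with products, direct sums and filtered colimits.

Let 𝒜(M) be the abelian category of quotients φ/ψ of definable subspaces ψ ≤ φ ≤ Mⁿ. Its morphisms are the linear maps with definable graph.

For a left Λ-module N, let 𝒟 be the definable subcategory of right modules generated by Hom_k(N,k). We use the following standard facts [He1, He2, Kr, Pr2].

* The pure-injectives in 𝒟 form a category equivalent to that of the injectives in Ind 𝒜(N).
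* The lattice of pp formulas in one variable for 𝒟 is opposite to the lattice of definable subspaces of N.
* Closed subsets of the spectrum of 𝒟 correspond, reversing order, to Serre subcategories 𝒮 of 𝒜(N). Irreducible sets correspond to meet-irreducible faces, and closures of points to realized subcategories.
* The elementary dual closed set corresponds in the same way to 𝒮^op ⊆ 𝒜(N)^op.

### 2.3. Coding a category in a Λ-module

**Lemma 2.1.** *Let k be infinite, and let 𝒜 be a k-linear abelian category whose skeleton has at most |k| morphisms. There is a left Λ-module N such that, for 𝒞 = 𝒜(N):*

1. *𝒜 is equivalent to a full abelian subcategory of 𝒞 closed under subquotients, and its objects are represented by definable subspaces of N.*
2. *If every nonzero object of Ind 𝒜 has a uniform subobject, the same holds in Ind 𝒞.*

Note that (1) makes Ind 𝒜 a full subcategory of Ind 𝒞 closed under subobjects, quotients and direct sums.

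*Proof.* Choose a faithful exact k-linear functor F from 𝒜 to vector spaces. Put V = ⊕_C F(C), summing over a skeleton. Let S be the unital algebra of operators on V generated by the maps F(f), extended by zero. Since dim_k k(t) = |k|, there is a k-linear surjection ε: k(t) → S.

Consider the k(t)-space V′ = (k(t)⊗V) ⊕ Hom_k(k(t),V). Define ι: V → V′ and π: V′ → V by

ι(v) = (1⊗v, 0),  π(f⊗v, h) = ε(f)v + h(1).

Then πfι = ε(f). If f₁,…,f_r are k-linearly independent, the map (πf_i)_i: V′ → V^r is onto.

Let N = V⊕V′. Let x act as 0 on V and as t on V′. Let y act as ι on V and as π on V′. Then V, V′, ι, π and the action of each element of k(t) are definable. For the Kronecker algebra, use two copies of N with the maps 1, x, y. This gives the same category 𝒞.

A definable subspace is a projection of the solution set of a finite system in unknowns v ∈ V^a and n ∈ V′^b. The equations are of two kinds: k(t)-linear equations in the n_j and ιv_i, and k-linear equations in the v_i and πn_j.

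Gaussian elimination turns the first kind into k-linear conditions on v, together with

n = Aιv + Bn′,

where A and B are matrices over k(t) and n′ is free. Let (f_r) be a k-basis for the span of the entries of B. The second kind then become S-linear equations in v and the elements π(f_r n′_s), and these elements take arbitrary values. This has two consequences.

(a) The definable subspaces of powers of V are those definable in the S-module V. A single S-formula involves only finitely many summands F(C), and its coefficients act as scalars on the sum of the others. Hence every definable subspace of F(C₁)×…×F(C_r) comes from a subobject in 𝒜. Applying this also to graphs gives (1). It also shows that V has length at most one modulo the Serre subcategory 𝒮₁ generated by 𝒜.

(b) Let θ ≤ V′ be definable, say by projection to n₁. If the first row of B is zero, then θ ≤ Σ_i A_{1i}ιV. If B_{1s} ≠ 0, then θ ≥ B_{1s}·⋂_r ker(πf_r). Hence V′ has length at most one modulo the Serre subcategory 𝒮₂ generated by V.

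For (2), let 0 ≠ Z ∈ Ind 𝒞 and put 𝒮₃ = 𝒞. Take the least i such that Z receives a nonzero map from an object of 𝒮_i. Filter the source, and take the first term of the filtration that is not killed. We obtain a nonzero Z′ ≤ Z which is a subquotient of an object of 𝒜, of V, or of V′, for i = 1, 2, 3 respectively.

If i = 1, the hypothesis applies to Z′. Otherwise Z′ has length at most one in Ind(𝒞/𝒮_{i−1}), and no nonzero subobject of Z′ vanishes there. So Z′ is uniform. ∎

## 3. Proof of Theorem A

Let Γ be the quiver with vertex set ω₁ and one arrow α → β for each α < β. Its path category is hereditary, so the finitely presented representations form an abelian category 𝒜. The category of all representations is Ind 𝒜. Let P_α be the projective representation generated at α.

**Lemma 3.1.** *Every nonzero element of 𝖬(𝒜) has [P_γ] as a summand for all sufficiently large γ. In fact, every nonzero C ∈ 𝒜 contains P_γ for all sufficiently large γ.*

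*Proof.* Choose γ₀ above all vertices in a finite projective presentation of C. For γ ≥ γ₀, the arrows induce an isomorphism

⊕_{β<γ} C(β) → C(γ).

Indeed, this holds for P_α when α < γ, by sorting paths by their last arrow, and it passes to cokernels.

In particular C(γ) ≠ 0. A nonzero element gives a map P_γ → C that is injective at γ. The displayed isomorphisms show inductively that it is injective at every later vertex. ∎

**Lemma 3.2.** *The zero subcategory is realized for 𝒜, but not for 𝒜^op.*

*Proof.* The constant representation k, with identity maps, is uniform. Its injective hull receives a nonzero map from every P_γ. By Lemma 3.1 it receives a nonzero map from every nonzero object of 𝒜.

Identify Ind(𝒜^op) with the left exact k-linear functors from 𝒜 to vector spaces, so that Hom(C,E) = E(C). Injectives are exact functors. An exact functor E is given by tensoring with the flat representation of Γ^op whose spaces are E_α = E(P_α).

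A representation E of Γ^op is flat if and only if

(∗) ⊕_{β>α} E_β → E_α is injective for every α.

Necessity follows from the inclusion ⊕_{β>α} P_β ≤ P_α. Conversely, (∗) makes the restriction of E to each finite full subquiver projective. Then E is the filtered colimit of the projectives induced from these restrictions.

Now let E be an indecomposable injective. Start with a nonzero homogeneous element. Close under linear combinations, under arrows, and under taking the components x_β ∈ E_β of elements in the image of a map (∗). Each vertex of Γ has countably many predecessors, so after ω steps we have a nonzero subrepresentation E′ of countable total dimension.

Both E′ and E/E′ satisfy (∗). Hence E′ defines an exact subfunctor of E. It is essential because E is uniform.

Choose γ with E′_γ = 0. A nonzero map P_γ → E in Ind(𝒜^op) would restrict to a nonzero map C → E′, for some subobject C of P_γ in 𝒜^op. But C is a quotient of P_γ in 𝒜, so E′(C) = 0. Therefore Hom(P_γ,E) = 0. ∎

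Since k is uncountable, Lemma 2.1 gives 𝒜 ⊆ 𝒞 = 𝒜(N). Let 𝒮 be the Serre subcategory of objects of 𝒞 with no nonzero subquotient in 𝒜. Let F be its face in 𝖬(𝒞).

A face not contained in F contains the class of a nonzero object of 𝒜. By Lemma 3.1, it contains [P_γ] for all large γ. These classes lie outside F, so F is meet-irreducible. Thus 𝒮 and 𝒮^op define dual irreducible closed sets.

We claim that 𝒮 is realized for 𝒞 if and only if 0 is realized for 𝒜. If E realizes 𝒮, its largest subobject in Ind 𝒜 is an indecomposable injective of Ind 𝒜 realizing 0.

Conversely, let E₀ realize 0, and let E be its injective hull in Ind 𝒞. Every C ∉ 𝒮 maps nontrivially to E, by injectivity. If C → E is nonzero, some subobject of C in 𝒞 maps nontrivially into E₀. That map factors through an object of 𝒜, so C ∉ 𝒮. This proves the claim.

The claim applies equally to the opposite categories. By Lemma 3.2, exactly one of the two dual closed sets has a generic point. Since Λ ≅ Λ^op, Theorem A holds on either side. ∎

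## 4. Adjoining a generic subspace

Fix a structure M. Write Y for M regarded as an object of 𝒜(M), and put X = Y².

An *extension* of M is a structure M′ in a larger language that satisfies exactly the same inclusions between pp formulas of the old language. It gives a faithful exact functor 𝒜(M) → 𝒜(M′). Objects, subobjects and morphisms coming from 𝒜(M) are called *old*.

A *ladder* is a sequence of definable subspaces

p₀ ≤ p₁ ≤ … ≤ T₁ ≤ T₀ = X

such that p_m ≠ T_m for all m, and T_m/p_m is a quotient of Y for m ≥ 1.

For v ∈ k^l and t ∈ X, write vt = (v₁t,…,v_l t). A nonzero v is a *direction* of a definable R ≤ X^l if

vT_m ≤ R + p_m^l

for some m, and hence for all larger m. The ladder is *tight* if, for every definable R ≤ X^l with no direction, there is an m such that R∩p_n^l ≤ p_m^l for all n.

**Lemma 4.1.** *Given a tight ladder, there is an extension M′ by one named subspace W ≤ X with the following properties, where K_m = W∩T_m.*

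* **(W1)** *p_m ≤ W and W+T_m = X for all m.*
* **(W2)** *If an old R ≤ X^l has no direction, then R∩W^l ≤ p_m^l for some m.*
* **(W3)** *For such R, we have vT_m ≰ R+W^l for all m and all v ≠ 0.*
* **(W4)** *An old subobject of X that contains some K_m contains some T_n.*

*In the old language, M is a direct summand of M′.*

*Proof.* The tautological element u_m = (t)_{t∈T_m} of X(M^{T_m}) satisfies a formula D if and only if T_m ≤ D. Put

H = ∏_m M^{T_m} / ⊕_m M^{T_m},

the reduced product, and let u be the class of (u_m). Then H satisfies all inclusions valid in M. Also u ∈ D(H) if and only if D contains some T_m.

Define B₀ = M⊕H and B_{n+1} = B_n ⊕ ⊕_{x∈X(B_n)} H_{n,x}. Here each H_{n,x} is a copy of H, with distinguished element u_{n,x}. Put M′ = ⋃B_n. Let W be spanned by all the p_m(M′) and all the elements x+u_{n,x}.

Then (W1) is clear. Property (W4) holds because u_{0,0} ∈ K_m.

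Suppose R has no direction. We claim:

(†) If z ∈ X(B₀)^l, w ∈ W^l and z+w ∈ R(M′), then w ∈ p_m^l for some m.

Write w as an element of some p_m^l plus a finite sum Σ v_{n,x}(x+u_{n,x}), with v_{n,x} ∈ k^l. If some v_{n,x} is nonzero, choose one with n maximal and project onto H_{n,x}. This gives v_{n,x}u ∈ (R+p_m^l)(H). By the choice of u, the vector v_{n,x} is a direction of R. This contradiction proves (†).

Taking z = 0 and using tightness gives (W2). For (W3), take z = vu in the copy of H inside B₀. If z ∈ R+W^l, then (†) gives z ∈ R+p_n^l for some n. So v would be a direction of R. ∎

By (W1) and the modular law, for n ≥ m,

(4.1) K_m + T_n = T_m and K_m/K_n ≅ T_m/T_n.

View a subobject R ≤ X^l×C as a relation, with images R(−) and inverse images R⁻¹(−). Every subobject of an old object C in 𝒜(M′) has the form R(W^l) with R old: introduce one variable in X for each occurrence of W in its formula. We use three rules, in which C′ ≤ C is old.

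* **(E1)** Replacing R by R+(p_m^l×0) changes neither R(W^l) nor the directions of R⁻¹(C′). So if v is such a direction, we may assume that vT_m ≤ R⁻¹(C′) and p_m^l×0 ≤ R, for some m ≥ 1.
* **(E2)** If R⁻¹(0) has a direction, then l can be lowered. Indeed, after (E1) and a change of basis in k^l, the relation R is invariant under adding T_m to the last X-coordinate. Since W+T_m = X, the condition that this coordinate lies in W can be dropped.
* **(E3)** If R⁻¹(C′) has no direction, then R(W^l)∩C′ = R(p_m^l)∩C′ for some m. This follows from (W2).

**Lemma 4.2.** *Every morphism in 𝒜(M′) between old objects is old.*

*Proof.* Let f: B → C have graph R(W^l), with l minimal. If R⁻¹(B×C) has no direction, the graph is old by (E3).

Otherwise assume vT_m ≤ R⁻¹(B×C). For t ∈ T_m choose (vt,b,c) ∈ R. Choose also w ∈ W^l with (w,b,f(b)) ∈ R. Subtracting shows that

vT_m ≤ R⁻¹(0×C) + W^l.

By (W3), R⁻¹(0×C) has a direction v′. By (E1), assume v′T_n ≤ R⁻¹(0×C).

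For t ∈ K_n there is a c with (v′t,0,c) ∈ R, and then c = f(0) = 0. So the old subobject {t : v′t ∈ R⁻¹(0)} contains K_n. By (W4), v′ is a direction of R⁻¹(0). This contradicts minimality, by (E2). ∎

A *seal* is an object U with subobjects q₀ ≤ q₁ ≤ … ≤ U₁ ≤ U₀ = U satisfying:

* **(S1)** Every θ ≤ U is *small*, meaning θ ≤ q_j for some j, or *large*, meaning θ+q_j ≥ U_j for some j.
* **(S2)** Every morphism Y → U/q_j has image in q_i/q_j for some i ≥ j.

These conditions refer to the category 𝒜(M), not to its Ind-completion.

**Lemma 4.3.** *Let U be a seal. If a subobject P ≤ U_j in Ind 𝒜(M) contains every q_i and no U_i, then U_j/P is uniform.*

*Proof.* A subobject of U_j properly containing P contains a finitely presented subobject that is not small. So it contains U_i for all large i. Two such subobjects therefore share some U_i, and U_i ≰ P. ∎

**Lemma 4.4.** *Every seal in 𝒜(M) remains a seal in 𝒜(M′). Also W, with q_m = p_m and U_m = K_m, is a seal in 𝒜(M′).*

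*Proof.* Adding some q_j to a subobject does not affect whether it is small or large.

*Old seals.* Condition (S2) persists by Lemma 4.2. For (S1), let θ = R(W^l) ≤ U and use induction on l. If R⁻¹(U) has no direction, then θ is old. Otherwise assume vT_m ≤ R⁻¹(U), as in (E1).

If the old subobject R(0) is large, so is θ. If not, then R(0) ≤ q_j for some j. The rule t ↦ R(vt) then defines an old morphism T_m/p_m → U/q_j. Its source is a quotient of Y, so its image lies in some q_i/q_j.

Thus, for R′ = R+(0×q_i), the vector v is a direction of R′⁻¹(0). By (E2), the inductive hypothesis applies to R′(W^l) = θ+q_i.

*The new seal.* Write θ ≤ W as W∩R(W^l), with R ≤ X^{l+1} old, and use induction on l. If R has no direction, θ is small by (W2).

Otherwise let (v,c) ∈ k^l×k be a direction, witnessed by m. Replace R by R+p_m^{l+1}; this replaces θ by θ+p_m. If c ≠ 0, then θ+p_m ≥ K_m. If c = 0, then (E2) lowers l. This proves (S1).

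Finally, a morphism Y → W/p_m ≤ X/p_m has image D/p_m with D old, by Lemma 4.2. If D had a direction, then T_n ≤ W for some n. This contradicts (W3) for R = 0, which has no direction because p_n ≠ T_n for all n. So D is small by (W2). ∎

**Lemma 4.5.** *A class of objects of 𝒜(M′) that is closed under quotients and extensions, and contains the old objects and all K_m, contains every object.*

*Proof.* Every object is a quotient of some R∩(W^l×C), with R and C old. Use induction on l, and put D = R⁻¹(C). For each m there is an exact sequence

0 → R∩(p_m^l×C) → R∩(W^l×C) → ((D+p_m^l)∩W^l)/p_m^l → 0.

The first term is old. If D has no direction, the last term vanishes for some m, by (W2).

Otherwise, after a change of basis, some D′ = D+p_m^l contains 0×T_m. By (W1) there is an exact sequence

0 → K_m → D′∩W^l → (D′/(0×T_m)) ∩ (W^{l−1}×X/T_m) → 0.

The inductive hypothesis applies to its last term. ∎

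## 5. A prediction principle

Put μ = 2^{ℵ₀} and λ = μ⁺, and enumerate k = {c_α : α<λ}. Our language has countably many initial symbols, the scalars, and binary symbols W_α for α<λ. The *indices* of a formula are the finitely many α for which c_α or W_α occurs in it.

Fix surjections e_γ: μ → γ for 0<γ<λ. A countable set I ⊆ λ is *coherent* if

I∩γ = e_γ[I∩μ] for every nonzero γ ∈ I.

Every countable set lies in a coherent one. The union of an increasing sequence of coherent sets is coherent.

A *move* is a nonempty coherent set together with a finite tuple of formulas whose indices lie in it. A *run* is a finite or infinite sequence of moves whose sets I₀ ⊆ I₁ ⊆ … have strictly increasing suprema. Its *support* is ⋃I_n.

The *colour* of a finite run with last set I_n consists of two things: the set I_n∩μ, and the sequence obtained from the run by replacing each ordinal by its position in the increasing enumeration of I_n. There are at most μ colours, and hence at most μ infinite sequences τ of colours.

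The ordinals δ<λ of cofinality ω that are ordinal multiples of μ form a stationary set. Partition it into stationary sets S_τ, one for each τ. For δ ∈ S_τ, let ℱ_δ be the set of infinite runs whose nonempty initial segments have colour sequence τ and whose support has supremum δ. Then |ℱ_δ| ≤ μ.

**Lemma 5.1.**

1. *The supports of distinct members of ℱ_δ have intersection bounded in δ.*
2. *Let 𝒯 be a nonempty set of finite runs, closed under initial segments. Suppose each member has one-move extensions in 𝒯 with arbitrarily large supremum below λ. Then some member of some ℱ_δ has all its finite initial segments in 𝒯.*

*Proof.* (1) The supports I and I′ have the same intersection with μ. By coherence, they agree below every common element. So if I∩I′ is unbounded in δ, then I = I′.

Equality of colours gives compatible order isomorphisms I_n → I′_n carrying one run to the other. Their union is an order automorphism of the well-ordered set I, so it is the identity. Hence the runs are equal.

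(2) For each τ consider the following game. At turn n, the first player chooses β_n<λ. The second player must extend her run by one move, staying in 𝒯, so that the new run has colour τ(n) and sup I_n > β_n. She wins if she can always move. By the Gale–Stewart theorem, this game is determined.

Suppose the first player had a winning strategy for every τ. There are at most μ such τ, and λ is regular. So we can build an infinite run through 𝒯 that at every turn exceeds the demands of all these strategies. It defeats the strategy for its own colour sequence, a contradiction.

Hence the second player has a winning strategy for some τ. For a closed unbounded set of δ, her replies to finite sequences of ordinals below δ have supremum below δ. Choose such a δ in S_τ, and let the first player play a sequence cofinal in δ. The resulting run lies in ℱ_δ. ∎

## 6. Proof of Theorem B

### 6.1. The construction

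Assign to the members of each ℱ_δ distinct ordinals α with δ<α<δ+μ. These intervals are disjoint, and no multiple of μ is assigned.

Let M₀ be the space of locally constant functions from the Cantor set to k. Name the graph of multiplication by each idempotent function e. The subspaces eY form an atomless Boolean lattice. Each formula involves only a finite partition of the Cantor set, so each object of 𝒜(M₀) is a finite sum of objects eY. In particular, it is a quotient of a power of Y.

We define structures M_α for α ≤ λ, using the symbols W_β with β<α. At the same time we declare each α<λ *special* or *standard*. Call α special if it is assigned a run, with support I_α, such that:

* the first two formulas of the successive moves define a tight ladder (p_m,T_m) in M_α;
* I_β ⊆ I_α for every special β ∈ I_α.

For special α, use this ladder. Otherwise call α standard, and use the ladder

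p_m = 0, T₀ = X, T_m = 0×Y for m ≥ 1,

which is trivially tight. Lemma 4.1 produces M_{α+1} and W_α.

Take unions at limit ordinals. The successor embeddings split in the old language, and pp formulas commute with directed unions. So each later structure is an extension of each earlier one.

Put 𝒜 = 𝒜(M_λ). Every object, subobject and morphism at a limit stage is defined at an earlier stage. By Lemma 4.4, every W_α is therefore a seal in 𝒜.

Call J ⊆ λ *closed* if I_β ⊆ J for every special β ∈ J. Initial segments of λ are closed, and so are unions of closed sets. Every countable set lies in a closed coherent set, by alternating the two closure operations. A subspace is *J-definable* if it has a definition in which W_β occurs only for β ∈ J. Arbitrary scalars and initial symbols are allowed.

**Lemma 6.1.** *If 0 ≠ Z ∈ Ind 𝒜 has no uniform subobject, then Hom(Y,Z) ≠ 0.*

*Proof.* Suppose Hom(Y,Z) = 0. The class of C ∈ 𝒜 with Hom(C,Z) = 0 is closed under quotients and extensions, and contains 𝒜(M₀).

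Suppose it contains 𝒜(M_α). Let f: K_m → Z be a morphism, where K_m comes from stage α. Then f kills each p_n. By Lemma 4.3 it kills some K_n with n ≥ m. By (4.1) it factors through an object of 𝒜(M_α), so f = 0.

By Lemma 4.5 the class contains 𝒜(M_{α+1}). By induction it is all of 𝒜, which forces Z = 0. ∎

The next lemma says that a standard W_s is also generic over later predicates that do not depend on it.

**Lemma 6.2.** *Let s be standard, and let J be closed with s ∉ J. If θ ≤ X^r is J-definable and contains no v(0×Y) with 0 ≠ v ∈ k^r, then θ∩W_s^r = 0.*

*Proof.* We prove this for (J∩α)-definable θ, by induction on α ≥ s. For α = s it is (W2). The only other nontrivial step is from α to α+1 when α ∈ J, in which case α>s.

Write θ = R(W_α^l) with R being (J∩α)-definable and l minimal. The ladder at α is (J∩α)-definable, because J is closed. So (E1) and (E2) preserve this condition on R. For every m, the inductive hypothesis applied to R(p_m^l) ≤ θ gives

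R(p_m^l) ∩ W_s^r = 0.

If R⁻¹(W_s^r) has no direction for the ladder at α, then (E3) finishes the proof.

Otherwise assume vT_m ≤ R⁻¹(W_s^r), as in (E1). For t ∈ T_m there is a unique z ∈ W_s^r with (vt,z) ∈ R. This defines a morphism T_m/p_m → W_s^r. Condition (S2) for W_s says that Hom(Y,W_s) = 0, so this morphism is zero. Then v is a direction of R⁻¹(0), which contradicts minimality by (E2). ∎

### 6.2. Uniform subobjects

**Proposition 6.3.** *Every nonzero object of Ind 𝒜 has a uniform subobject.*

*Proof.* Suppose Z is a counterexample. By Lemma 6.1 there is a nonzero map Y → Z. Compose it with the first projection X → Y, and let P ≤ X be the kernel.

Define ρ₁,ρ₂: X → Y by ρ₁(y,y′) = y′ and ρ₂(y,y′) = y+y′. For standard s, the first projection maps W_s onto Y by (W1). Hence

(6.1) ρ₁W_s + ρ₂W_s = Y.

Let 𝒯 consist of the finite runs with closed sets I_m and formulas (p_m,T_m,g_m) that satisfy the following conditions, wherever they apply.

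1. p₀ = 0×Y, T₀ = X, and p_m ≤ p_{m+1} ≤ T_{m+1} ≤ T_m.
2. g_m defines an epimorphism Y → T_m/p_m.
3. p_m ≤ P, T_m ≰ P, and T_m ≰ T_{m+1}+P.
4. There are a standard s_m ∈ I_{m+1} with s_m > sup I_m, and ρ ∈ {ρ₁,ρ₂}, such that T_{m+1}/p_m ≤ g_m(ρW_{s_m}).

*Step 1: 𝒯 satisfies the hypothesis of Lemma 5.1(2).* A first move exists with arbitrarily large supremum, taking g₀ to be the natural isomorphism.

Given a run ending at move m, choose a standard s_m > sup I_m as large as desired. By (6.1), for some ρ the subobject T′ defined by T′/p_m = g_m(ρW_{s_m}) is not contained in P.

The image of T′ in Z is not simple, so it has a nonzero proper subobject Z′. Lemma 6.1 gives a nonzero map

Y → Z′ ≤ T′/(T′∩P).

Since Y is finitely presented, this lifts to a map Y → T′/p_{m+1}, for some p_{m+1} ∈ 𝒜 with p_m ≤ p_{m+1} ≤ T′∩P. Let T_{m+1}/p_{m+1} be its image, and let g_{m+1} be the induced epimorphism. Choose a closed coherent I_{m+1} containing I_m, s_m and the indices of the new formulas. Conditions (1)–(4) hold.

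Lemma 5.1 now gives an infinite run through 𝒯 that lies in some ℱ_δ. Let α be its assigned ordinal and I its support. The set I is closed, and (p_m,T_m) is a ladder in M_α.

*Step 2: this ladder is tight in M_α.* Let R ≤ X^l be definable in M_α and have no direction. For each of the finitely many W_β occurring in its definition, take the closed set

* β+1, if β<δ;
* {β}, if β ≥ δ is standard;
* {β}∪I_β, if β ≥ δ is special.

Let J₀ be the union of these sets. In the third case δ<β<α, so β is assigned to a different member of ℱ_δ. By Lemma 5.1(1), J₀∩I is bounded in δ.

The s_m lie in I and are cofinal in δ, so we can choose s = s_m ∉ J₀. The set J = J₀∪{β : β<s} is closed and omits s. The subspace

R̃ = {y ∈ Y^l : g_m^l(y) ∈ (R+p_m^l)/p_m^l}

is J-definable. It contains no vY with v ≠ 0, since such a v would be a direction of R.

Take ρ from condition (4). Since ρ(0,y) = y, Lemma 6.2 applies to the inverse image of R̃ under ρ^l. It gives R̃∩(ρW_s)^l = 0. By condition (4),

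R∩T_{m+1}^l ≤ p_m^l.

Every p_n lies in T_{m+1}, so the ladder is tight.

*Step 3: the contradiction.* By Step 2, α is special, so W_α was constructed from this ladder. The subobject P contains every p_m. It contains no K_m, because K_m+T_{m+1} = T_m while T_m ≰ T_{m+1}+P.

By Lemma 4.3, W_α/(W_α∩P) is a uniform subobject of Z. ∎

### 6.3. Conclusion

The category 𝒜 has at most λ = |k| morphisms. Apply Lemma 2.1 to obtain N, and let 𝒟 be the definable subcategory generated by Hom_k(N,k). By Proposition 6.3 and Lemma 2.1(2), every nonzero object of Ind 𝒜(N) has a uniform subobject. So 𝒟 contains no superdecomposable pure-injective.

The subobjects eY give an atomless Boolean sublattice of the definable subspaces of N. Dually, they give one in the lattice of pp formulas for 𝒟.

The width of a modular lattice is defined if and only if transfinitely collapsing the intervals that are chains eventually gives the trivial lattice [Pr1, 10.7]. One such collapse identifies a<b only if they are joined by finitely many consecutive intervals that are chains. If n intervals suffice, then [a,b] has Goldie dimension at most n. So no stage identifies two distinct elements of an atomless Boolean sublattice. The width of 𝒟 is therefore undefined, and Theorem B follows. ∎
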